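\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{main}{Theorem}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb{C})}

\begin{document}

\title{Trace fields and bounded height for random 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the invariant trace field of a random Heegaard splitting of genus $g\ge2$ has degree exponential in the length of the random walk, and hence exponential in the volume. More generally, outside an event of exponentially small probability, the fundamental group has only finitely many conjugacy classes of non-elementary representations into $\SL$, and each of them has a trace field of exponential degree. The same holds for random mapping tori.

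The main step is a bounded height theorem for these representations. It rests on a height inequality that is uniform over isotropic subvarieties of the character variety of the surface.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be the boundary of a handlebody $H_g$ of genus $g\ge2$. A mapping class $f\in\mathrm{Mod}(\Sigma)$ determines two closed 3-manifolds, the Heegaard splitting $M_f=H_g\cup_fH_g$ and the mapping torus $T_f$. Following Dunfield and Thurston \cite{DT}, one obtains a \emph{random 3-manifold} by taking $f=f_n=s_1\cdots s_n$, where the $s_i$ are independent with a common law $\mu$. We always assume that the support of $\mu$ is a finite symmetric generating set of $\mathrm{Mod}(\Sigma)$, and we write $\PP_n$ for the law of $f_n$.

The geometry of these manifolds is by now well understood. They are hyperbolic by work of Maher \cite{Ma10}, their volume grows linearly in $n$ \cite{Vi}, and Feller, Sisto and Viaggi \cite{FSV} have built bilipschitz models for them. Much less is known about their arithmetic. The basic invariant here is the \emph{invariant trace field} of $M=\mathbb{H}^3/\Gamma$, that is, the number field
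\[
k(M)=\Q(\tr^2\gamma:\gamma\in\Gamma).
\]
It depends only on the commensurability class of $M$ \cite{MR}. As an application of the models, it is shown in \cite{FSV} that a random $M_f$ is not arithmetic and avoids any given commensurability class. To our knowledge it was not known whether the degree of $k(M_f)$ tends to infinity. We determine its order of growth.

\begin{main}\label{main:field}
There exist $c,C>0$ such that
\[
\PP_n\left[M_f\text{ is hyperbolic and }e^{cn}\le[k(M_f):\Q]\le e^{Cn}\right]\ge1-Ce^{-cn}.
\]
The same holds for $T_f$.
\end{main}

Thus $\log[k(M_f):\Q]$ is comparable with the volume of $M_f$. The upper bound is a consequence of B\'ezout's theorem, and the work lies in the lower bound.

The proof makes no use of discreteness. Call a representation into $\SL$ \emph{non-elementary} if its image contains two loxodromic elements without a common fixed point.

\begin{main}\label{main:reps}
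There exist $c,C>0$ such that the following hold with $\PP_n$-probability at least $1-Ce^{-cn}$, for $M=M_f$ and for $M=T_f$.
\begin{enumerate}
\item There are only finitely many conjugacy classes of non-elementary representations $\pi_1(M)\to\SL$.
\item The traces of each of them generate a number field of degree between $e^{cn}$ and $e^{Cn}$.
\end{enumerate}
\end{main}

In particular all these representations are locally rigid. We also get a quantitative form of the commensurability statement of \cite{FSV}.

\begin{maincor}\label{main:comm}
There exist $c,C>0$ such that, with $\PP_n$-probability at least $1-Ce^{-cn}$, the following holds. If a closed orientable hyperbolic 3-manifold is commensurable with $M_f$, or receives a map of non-zero degree from $M_f$, then all its triangulations have at least $cn$ tetrahedra.
\end{maincor}

\subsection*{Bounded height}
Let $X$ be the $\mathrm{SL}_2$-character variety of $\Sigma$, and let $L\subset X$ consist of the characters that factor through $\pi_1(H_g)$. The characters of $\pi_1(M_{f_n})$ form the set $L\cap f_nL$, and those of $\pi_1(T_{f_n})$ restrict to fixed points of $f_n$. Let $X_n$ denote either $L\cap f_nL$ or this fixed point set. A point $x\in X_n$ has a trajectory $x_t=f_t^{-1}x$, $0\le t\le n$. We measure it with a logarithmic Weil height $h$ on $X$. The a priori bound for an isolated point of $X_n$ is $h(x_t)\le e^{Cn}$, which is too weak for our purposes.

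\begin{main}\label{main:height}
There exist $c,C>0$ such that, for every integer $1\le R\le cn$, the following holds with probability at least $1-Cne^{-R}$. Every non-elementary algebraic point $x\in X_n$ satisfies $h(x_t)\le e^{CR}$ for all $0\le t\le n$.
\end{main}

So, with asymptotic probability 1, the heights are polynomial in $n$.

Here is the idea. The variety $L$ and the graphs of mapping classes are isotropic for Goldman's symplectic form. We show that, on an isotropic variety, the height of a general point is controlled by the traces of a pants decomposition. The pants decomposition is taken from a fixed finite list, and the multiplicative constant does not depend on the variety, however large its degree (Proposition \ref{control}). It follows that a high twist along a suitable pants decomposition expands heights, and that the rest of the walk is unlikely to undo this. We deduce a maximum principle for $t\mapsto h(x_t)$.

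\subsection*{From heights to degrees}
The walk also expands the degrees of algebraic curves in $X$. Hence traces taken at widely separated times satisfy no polynomial relation of small degree along a given curve. On the other hand, an interpolation argument shows that the points of small degree, with small height at those times, lie on few hypersurfaces given by such relations. By induction on the dimension there are few such points, and each of them is unlikely to keep a small height for long.

\subsection*{Related work}
The closest results concern Dehn filling. Extending a theorem of Hodgson, Jeon \cite{Je} proved that only finitely many hyperbolic 3-manifolds have bounded volume and bounded trace field degree. He did so by bounding heights, using Habegger's theorem \cite{Ha09}, and we follow him in approaching degrees through heights. Garoufalidis and Jeon \cite{GJ} estimate the degree for fillings of one cusp, assuming Lehmer's conjecture. In these results the constants depend on the cusped manifold. For arithmetic manifolds of bounded rank the degree is bounded \cite{Ze}, in contrast with Theorem \ref{main:field}. Character varieties of random finitely presented groups have been studied by Becker, Breuillard and Varj\'u through reduction modulo primes; see \cite{BrG}.

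Several of our techniques have precedents. Bounding heights by ratios of degrees is the mechanism of \cite{Ha09,Ha17}, and of the height bounds for periodic points of cohomologically hyperbolic maps in \cite{MS}. Our use of isotropy is in the spirit of Hatcher's theorem on boundary slopes \cite{Hat}, and the appearance of matroids in limits of intersection numbers is familiar from \cite{BH}. The decomposition of the walk in Section \ref{s:expansion} is adapted from Gou\"ezel \cite{Gou}. Lower bounds for Galois orbits were derived from the method of Bombieri and Pila \cite{BP} by Schmidt \cite{Sc}, and in a dynamical setting in \cite{BJS}. For periodic points of polarized endomorphisms see also \cite{YD}.

Randomness is essential to our argument. We do not decide whether all hyperbolic 3-manifolds of bounded Heegaard genus and bounded trace field degree lie in finitely many commensurability classes.

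\subsection*{Overview}
Section \ref{s:prelim} collects the tools. Part \ref{p:one} (Sections \ref{s:degrees} and \ref{s:control}) is deterministic and proves the height inequality on isotropic varieties. Part \ref{p:two} (Sections \ref{s:expansion} and \ref{s:height}) applies it along the walk and proves Theorem \ref{main:height}. Part \ref{p:three} (Sections \ref{s:small} and \ref{s:proofs}) passes from heights to degrees and proves the other results. Two auxiliary lemmas are proved in the appendices.

\section{Preliminaries}\label{s:prelim}

Put $G=\mathrm{Mod}(\Sigma)$ and $\xi=3g-3$. The letters $c,C$ denote positive constants that may change from line to line. They depend only on $\Sigma$, $\mu$ and choices made once and for all.

\subsection{Heights and sizes}
Unless we say otherwise, varieties, closed sets and open sets are defined over $\Q$, varieties are irreducible over $\Q$, and points have coordinates in $\overline\Q\subset\CC$. A variety of dimension $0$ is thus one Galois orbit.

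Let $h$ be the absolute logarithmic Weil height on $\overline\Q$, and let $|\cdot|_1$ be the sum of the absolute values of the coefficients of a polynomial. We use the following standard facts \cite[Chapter 1]{BG}.
\begin{enumerate}[(H1)]
\item If $F_1,F_2\in\Z[z_1,\dots,z_m]$ have degree at most $D_i$ in $z_i$ and $F_2(a)\ne0$, then $h(F_1(a)/F_2(a))\le\sum D_ih(a_i)+\log\max(|F_1|_1,|F_2|_1)$.
\item If $F\in\Z[z_1,\dots,z_m,w]$, $F(a,b)=0$ and $F(a,\cdot)$ is not the zero polynomial, then $h(b)\le\sum(\deg_{z_i}F)h(a_i)+O_F(1)$.
\item If $a\ne0$, then $\log|a|\ge-[\Q(a):\Q]\,h(a)$.
\end{enumerate}
The first two also hold, without additive terms, for the degree of a function in a function field of one variable.

\begin{dfn}[Size]
The \emph{size} $\|Z\|$ of a closed set $Z\subset\mathbb{A}^m$ is the least $S\ge2$ such that $Z$ is cut out by integer polynomials of degree at most $S$ whose coefficients have absolute value at most $e^S$.
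\end{dfn}

The ambient dimension $m$ will always be bounded. The geometric and arithmetic B\'ezout inequalities, together with the equations provided by Chow forms, give the following (see \cite[Section 2]{KPS}).
\begin{enumerate}
\item[(S)] A closed set $Z$ has at most $\|Z\|^C$ irreducible components. Each of them, and the closure of its image under any coordinate projection, has degree and size at most $\|Z\|^C$.
\end{enumerate}

\begin{dfn}[Generic Inequality]
Let $Y$ be a closed subvariety of $\mathbb{A}^m$, and let $a,b$ be real functions on its points. If $\dim Y=0$, we write $a\preceq_Yb$ when $a\le b+C$ on $Y$. If $\dim Y>0$, we write $a\preceq_Yb$ when $a\le b+\|Y\|^C$ outside a union of at most $\|Y\|^C$ proper closed subsets of $Y$, each of size at most $\|Y\|^C$. The implied constant $C$ is never allowed to depend on $Y$.
\end{dfn}

\subsection{The character variety}
The variety $X$ is affine, absolutely irreducible and of dimension $2\xi$. The ring $\Q[X]$ is generated by the traces $\tr_\alpha$ of simple closed curves. The group $G$ acts on $X$ so that $\tr_{\phi\alpha}(\phi x)=\tr_\alpha(x)$. The irreducible characters form a smooth open set, which carries Goldman's $G$-invariant symplectic form $\omega$ \cite{Go84}. This form is defined over $\Q$.

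Fix an ordered pants decomposition $P=(\alpha_1,\dots,\alpha_\xi)$ such that, for each $i\le\xi$, exactly one component of $\Sigma-(\alpha_1\cup\dots\cup\alpha_{i-1})$ is not a pair of pants. For example, first cut $\Sigma$ into a sphere with $2g$ holes and then cut off one pair of pants at a time. Fix \emph{coordinates} on $X$, namely $N$ traces of simple closed curves that generate $\Q[X]$ and include the traces of $P$.

We work in $X^p$ with $p\in\{1,2\}$. For $y\in X^p$, let $h(y)$ be the sum of the heights of all coordinates of $y$, and let $h_P(y)$ be the sum over the coordinates that come from $P$. If $\phi\in G^p$ has entries of word length at most $t$, then by induction on $t$ the coordinates of $\phi y$ are polynomials in those of $y$ of degree and logarithmic height at most $e^{Ct}$, and
\begin{equation}\label{trivial}
1+h(\phi y)\le e^{Ct}(1+h(y)),\qquad\|\phi Z\|\le e^{Ct}\|Z\|.
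\end{equation}
So boundedly many generic inequalities can be combined, and they can be transported by elements of a fixed finite subset of $G^p$.

\begin{dfn}[Isotropic]
We call a closed subvariety of $X$ \emph{isotropic} if it has dimension at most $1$ or lies in $\phi L$ for some $\phi\in G$. We call a closed subvariety of $X^2$ \emph{isotropic} if it lies in the graph of some $\phi\in G$.
\end{dfn}

This class is stable under $G^p$ and under passing to subvarieties. The form $\omega$, or $\omega\oplus(-\omega)$ when $p=2$, vanishes on the smooth irreducible characters of an isotropic variety. For $L$ the reason is that $\omega$ is a cup product and $H^2(\pi_1(H_g))=0$.

A point of $X^p$ is \emph{non-elementary} if all its entries are, and a variety is \emph{non-elementary} if it contains such a point.

\subsection{Fenchel--Nielsen functions}
Lift Teichm\"uller space $\mc T$ to a component of $X(\R)$. It is Zariski dense in $X$. Let $\mc K$ be the ring of real analytic functions on $\mc T$ that are algebraic over $\Q(X)$. Elements of $\mc K$ are algebraically independent exactly when their differentials are independent at some point. Any finitely many non-zero elements of $\mc K$ can be viewed as nowhere vanishing regular functions on an irreducible finite \'etale cover $\tilde U$ of a non-empty open set $U\subset X$.

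Let $Q$ be a pants decomposition, with the usual length and twist parameters $\ell_\alpha,\theta_\alpha$ for $\alpha\in Q$. Set
\[
l_\alpha=e^{\ell_\alpha/2},\qquad m_\alpha=e^{\theta_\alpha/2}.
\]
Then $\tr_\alpha=\pm(l_\alpha+l_\alpha^{-1})$, and the formulas for the lengths of transversals \cite[Section 3.3]{Bu} show that $m_\alpha\in\mc K$. These $2\xi$ functions form a transcendence basis of $\mc K$. After rescaling $\omega$ by a rational number, Wolpert's formula \cite{Wo,Go86} reads
\begin{equation}\label{wolpert}
\omega=\sum_{\alpha\in Q}d\log l_\alpha\wedge d\log m_\alpha.
\end{equation}
Being algebraic, this identity holds on all of $\tilde U$. Let $\tau_Q$ be the product of the Dehn twists along the curves of $Q$.

\begin{lem}\label{twist}
There is $C=C(Q)$ such that, for every integer $K\ge1$, the inequality
\[
K\,h(l_\alpha)\le C\left(h(x)+h(\tau_Q^{2K}x)+1\right)\qquad(\alpha\in Q)
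\]
holds for all $x$ in a non-empty open set, which may depend on $K$. Here $l_\alpha$ is evaluated at any point of $\tilde U$ above $x$.
\end{lem}

\begin{proof}
Choose a non-trivial relation $F(x,m_\alpha)=0$. The element $\tau_Q^2$ preserves the lift of $\mc T$ and adds $\pm2\ell_\alpha$ to $\theta_\alpha$. Hence $F(\tau_Q^{2K}x,m_\alpha l_\alpha^{\pm2K})=0$ on $\tilde U$. Suppose that the leading coefficient of $F$ vanishes neither at $x$ nor at $\tau_Q^{2K}x$. Then (H2) bounds $h(m_\alpha)$ and $h(m_\alpha l_\alpha^{\pm2K})$ by the right-hand side, and the sum of these heights is at least $2Kh(l_\alpha)$.
\end{proof}

\subsection{Random walks and escape from subvarieties}
A \emph{walk} on $G^p$ will be a process $\gamma_t=\sigma_t\cdots\sigma_1$, where the $\sigma_i$ are independent and identically distributed, and their entries are independent with law $\mu$ or its reflection $\check\mu$. There are finitely many such laws, so constants can be chosen to work for all of them.

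Let $G_0$ be the subgroup of $G$ formed by the words of even length in the support of $\mu$. It has index at most 2. Every element of $G_0^p$ lies in the support of $\gamma_t$ for all large even $t$. If $G_0\ne G$, then $G_0$ contains no twist along a non-separating curve, since these twists are conjugate and generate $G$. In either case $G_0P=GP$.

The next lemma is proved in Appendix \ref{a:dense}.

\begin{lem}\label{dense}
The $G$-orbit of a non-elementary point is Zariski dense in $X$.
\end{lem}

\begin{lem}\label{escape}
Let $U\subset X$ be open and non-empty, and let $T\ge1$. Then
\[
\frac1m\sum_{j=0}^{m-1}\PP[\gamma_{jT}y\notin U^p]\stackrel{m\to\infty}{\longrightarrow}0
\]
uniformly over the non-elementary points $y\in X^p$.
\end{lem}

\begin{proof}
It suffices to treat $p=1$. We use Furstenberg's argument on atoms of stationary measures. Let $\mc V$ be the countable set of closed subvarieties of $X$, with the constructible topology. It is compact and Hausdorff, and the sets $\{V:V\subset Z\}$, for $Z$ closed, are open and closed in it. So the set $\mc V_0$ of subvarieties that lie in no proper closed $G$-invariant set is compact. By Lemma \ref{dense} it contains the Galois orbits of the non-elementary points.

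If the lemma fails, a limit of averaged laws of $\gamma_{jT}y$ is a probability measure on $\mc V_0$ that is stationary for the law of $\gamma_T$ and charges some proper subvariety. The proper subvarieties of maximal mass form a finite set. By stationarity this set is preserved by the support of $\gamma_T$, which generates a subgroup of finite index. The union of the $G$-translates of its members is then a proper closed invariant set. This contradicts the definition of $\mc V_0$.
\end{proof}

\part{Heights on isotropic varieties}\label{p:one}

\section{Degrees of projections}\label{s:degrees}

In this section $Y$ is any variety of dimension $r\ge1$. For an $r$-tuple $B$ of rational functions on $Y$, put $d(B)=[\Q(Y):\Q(B)]$ if $B$ is a transcendence basis, and $d(B)=0$ otherwise. This is the number of points in a general fibre of $B:Y(\CC)\dashrightarrow\CC^r$. We write $+$ and $-$ for adding and removing an entry of a tuple.

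Let $B=(b_1,\dots,b_r)$ satisfy $d(B)>0$, and let $z\in\Q(Y)$. Let $F(B,z)=0$ be the irreducible integer relation among these functions. If $F$ has degree $e$ in $z$ and degree $e_j$ in $b_j$, then computing degrees through the field $\Q(B,z)$ gives
\begin{equation}\label{ratio}
\frac{e_j}{e}=\frac{d(B-b_j+z)}{d(B)}.
\end{equation}

\subsection{A form of Cramer's rule}

\begin{lem}\label{cramer}
Put $\lambda_j=2r\,d(B-b_j+z)/d(B)$.
\begin{enumerate}[(a)]
\item For every $(r-1)$-tuple $A$ we have $d(A+z)\le\sum_j\lambda_j\,d(A+b_j)$.
\item Outside a proper closed subset of $Y$ we have $h(z)\le\sum_j\lambda_jh(b_j)+O(1)$.
\item If $Y$ is closed in $X^p$ and $z,b_j$ are coordinates, then $h(z)\preceq_Y\sum_j\lambda_jh(b_j)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D_j=2re_j$. We look for integer polynomials, not all zero, with
\begin{equation}\label{aux}
z^{2e}F_2-F_1=F_3F.
\end{equation}
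We require that $F_1,F_2$ have degree less than $e$ in $z$ and at most $D_j$ in $b_j$, and that $F_3$ has degree less than $2e$ in $z$ and at most $D_j-e_j$ in $b_j$. With $\Pi=\prod(D_j+1)$, this is a homogeneous linear system of $3e\Pi$ equations in
\[
2e\Pi+2e\Pi\prod_j\Big(1-\frac{e_j}{D_j+1}\Big)>3e\Pi
\]
unknowns. So it has a non-zero solution. Comparing degrees in $z$ shows that $F_2\ne0$, and then that $F_2(B,z)$ does not vanish identically on $Y$.

Thus $z^{2e}=F_1/F_2$ on $Y$. Where $F_2\ne0$, property (H1) gives
\[
2e\,h(z)\le e\,h(z)+\sum_jD_jh(b_j)+\log\max(|F_1|_1,|F_2|_1).
\]
With \eqref{ratio} this proves (b). If $A$ is algebraically independent, then $d(A+\cdot)$ is the degree in the function field of one variable $\Q(Y)/\Q(A)$, and the same computation proves (a). If $A$ is dependent, then (a) is trivial.

For (c), by (S) the polynomial $F$ divides a non-zero integer polynomial of degree and logarithmic height at most $\|Y\|^C$. By Gelfond's inequality $F$ obeys bounds of the same form. Solving \eqref{aux} by minors, we get such bounds for $F_1$ and $F_2$ too.
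\end{proof}

\subsection{Relations between logarithmic forms}
Put $\Omega_B=\bigwedge_{b\in B}d\log b$. The next lemma is the source of all estimates that use isotropy.

\begin{lem}\label{forms}
Let $E$ be a finite family of nowhere vanishing regular functions on $Y$, and let $D$ be the maximum of $d(B)$ over the $r$-tuples from $E$. Suppose that $\Omega_{B_0}=\sum_{i=1}^s\pm\Omega_{B_i}$ for $r$-tuples $B_i$ from $E$. Then
\[
d(B_0)^{r+1}\le2s\,(16r|E|D)^r\sum_{i=1}^sd(B_i).
\]
\end{lem}

\begin{proof}
We may assume that $d=d(B_0)>0$. Give $(\CC^*)^r$ the Haar measure $\prod d\log|b_j|\,d\arg b_j$, and let $|\Omega_B|^2$ be its pull-back by $B$. Let $\Box_\rho$ be the set where $|\log|b_j||\le\rho$ for all $j$. Its measure is $(4\pi\rho)^r$.

Take $z\in E$, and write its relation with $B_0$ as $F=\sum_{i=0}^ea_i(b)z^i$. Both $a_0$ and $a_e$ are non-zero. For general $b$, the roots $z_1,\dots,z_e$ of $F(b,\cdot)$ satisfy
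\[
\sum_i\big|\log|z_i|\big|=2\log\mathrm{M}(F(b,\cdot))-\log|a_0(b)|-\log|a_e(b)|,
\]
where $\mathrm M$ is the Mahler measure. On $\Box_\rho$ we have $\log\mathrm{M}(F(b,\cdot))\le\rho\sum e_j+O(1)$, with an error independent of $\rho$. By Jensen's formula, the mean of $\log|a_0|$ over a torus $\{|b_j|=\mathrm{const}\}\subset\Box_\rho$ is at least the logarithm of the modulus of its lexicographically leading term. This is at least $-\rho\sum e_j$, and the same holds for $a_e$. Each root is the value of $z$ at $d/e$ points of the fibre of $B_0$. By \eqref{ratio}, the mean over $b\in\Box_\rho$ of
\[
\sum_{B_0(y)=b}\big|\log|z(y)|\big|
\]
is therefore at most $4r\rho D+O(1)$.

Put $\rho'=16r|E|D\rho/d$, and let $W\subset Y(\CC)$ be the set where $|\log|z||\le\rho'$ for all $z\in E$. By Markov's inequality, for large $\rho$ a fibre over $\Box_\rho$ has on average at least $d/2$ points in $W$. Using the Cauchy--Schwarz inequality pointwise, we obtain
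\[
\frac d2(4\pi\rho)^r\le\int_W|\Omega_{B_0}|^2\le s\sum_{i=1}^s\int_W|\Omega_{B_i}|^2\le s\,(4\pi\rho')^r\sum_{i=1}^sd(B_i).\qedhere
\]
\end{proof}

\section{Controlling pants decompositions}\label{s:control}

The goal of this section is the following statement.

\begin{pro}\label{control}
There exist a finitely supported probability measure $\nu$ on $G_0$, a non-empty open set $U\subset X$ and a constant $C_0$ with the following property. If $Y\subset X^p$ is isotropic and meets $U^p$, then the set of $u\in G_0^p$ such that
\begin{equation}\label{eq:control}
h(uy)\preceq_YC_0\,h_P(uy)
\end{equation}
has $\nu^p$-measure at least $31/32$.
\end{pro}

When \eqref{eq:control} holds, with the constants of the proposition, we say that $u$ \emph{controls} $Y$.

\subsection{Curves in general position}
We build a random pants decomposition $Q=(\beta_1,\dots,\beta_\xi)$ one curve at a time. Suppose that $\beta_j=\psi\alpha_j$ has been chosen for $j<i$, where $\psi\in G$. Let $W$ be the component of the complement of these curves that is not a pair of pants. Let $\mc O$ be the orbit of $\psi\alpha_i$ under the mapping classes supported in $W$. Let $\mc K'\subset\mc K$ consist of the functions that are invariant under the twist flows along $\beta_1,\dots,\beta_{i-1}$.

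\begin{lem}\label{position}
There are arbitrarily large finite sets $\mc F\subset\mc O$ such that $\mc K'$ is algebraic over the field generated by the traces of $\beta_1,\dots,\beta_{i-1}$ and of any $2\xi$ members of $\mc F$.
\end{lem}

\begin{proof}
Fix a point of $\mc T$. In its cotangent space, let $V$ be the annihilator of the twist vectors of $\beta_1,\dots,\beta_{i-1}$. Then $\dim V=2\xi-i+1$, and this number bounds the transcendence degree of $\mc K'$.

The map $\lambda\mapsto d\ell_\lambda$ from measured laminations to the cotangent space is continuous and injective (\cite{Ke}, or \cite[Theorem 5.1]{Th}). Let $\mc{ML}(W)$ be the space of measured laminations in the interior of $W$ without peripheral leaves. The laminations $\lambda+\sum_{j<i}a_j\beta_j$, with $\lambda\in\mc{ML}(W)$ and $a_j>0$, form a manifold of dimension $2(\xi-i+1)+i-1=\dim V$, which is mapped into $V$. By invariance of domain, the image of $\mc{ML}(W)$ in $V'=V/\langle d\ell_{\beta_j}:j<i\rangle$ has non-empty interior.

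The orbit $\mc O$ is dense in the projectivization of $\mc{ML}(W)$. So its image in $V'$ lies in no finite union of hyperplanes. We can therefore choose inductively an infinite sequence in $\mc O$ any $\dim V'$ of whose members give a basis of $V'$. Their traces, together with those of $\beta_1,\dots,\beta_{i-1}$, form a transcendence basis of $\mc K'$.
\end{proof}

For each history $\beta_1,\dots,\beta_{i-1}$, fix such a set with $|\mc F|\ge128\xi^2$ and choose $\beta_i$ uniformly in it. Write the resulting pants decomposition as $Q=u^{-1}P$ with $u\in G_0$. The law of $u$ is our measure $\nu$.

Let $E_0\subset\mc K$ be the finite set that contains, for every $u$ in the support of $\nu$, the coordinates of $ux$ and the functions $l_\alpha,m_\alpha$ of $u^{-1}P$. Whenever $z\in E_0$ is algebraic over a subset $A\subset E_0$, fix a relation that expresses this. Choose a finite \'etale cover $\tilde U\to U$, with $U$ inside the irreducible characters, on which the members of $E_0$ and the leading coefficients of these relations are regular and vanish nowhere. Let $E$ be the family of functions on $\tilde U^p$ formed by one copy of $E_0$ for each factor.

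\subsection{The proof of Proposition \ref{control}}
Suppose first that $\dim Y=0$, and consider one entry $x$ of a point of $Y$. In the set $\mc F$ from which $\beta_1$ is drawn, mark $2\xi$ curves whose traces at $x$ have the smallest heights. By Lemma \ref{position} and (H2), if $\beta_1$ is not marked, then $h(ux)\le Ch(\tr_{\beta_1}(x))+C$. Since $\tr_{\beta_1}(x)=\tr_{\alpha_1}(ux)$, this settles the case of dimension $0$.

Now let $r=\dim Y\ge1$. Let $\tilde Y$ be a component of the preimage of $Y$ in $\tilde U^p$. We compute degrees on $\tilde Y$, and let $D$ be the maximum of $d(B)$ over the $r$-tuples from $E$. We regard $Q=u^{-1}P$ as a pants decomposition of $p$ copies of $\Sigma$.

\medskip
\noindent\textbf{Claim.} \emph{There is $\delta>0$, independent of $Y$, such that with probability at least $31/32$ some $r$-tuple $B$ of traces of curves of $Q$ has $d(B)\ge\delta D$.}
\medskip

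The claim implies the proposition. Indeed, ratios of degrees of tuples of functions on $Y$ do not change when we pass to $\tilde Y$. So we can apply Lemma \ref{cramer}(c) to each coordinate of $uY$, with all $\lambda_j\le2r/\delta$.

Suppose that the claim fails for a sequence of varieties $Y_j$ and of numbers $\delta_j\to0$. After passing to a subsequence, $p$ and $r$ are constant and $d(B)/D$ converges for every $r$-tuple $B$ from $E$. Call $B$ a \emph{basis} if the limit is positive. There is at least one basis. We reach a contradiction by showing that, with probability at least $31/32$, the traces of $Q$ contain a basis.

\smallskip
\textbf{Step 1.} \emph{The bases define a matroid on $E$.} Let $B,B'$ be bases and $z\in B'$. Lemma \ref{cramer}(a) with $A=B'-z$ gives
\[
d(B')\,d(B)\le2r\sum_{b\in B}d(B-b+z)\,d(B'-z+b).
\]
So $B'-z+b$ is a basis for some $b\in B$, which is the exchange axiom. Denote the closure operator of the matroid by $\mathrm{cl}$.

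\smallskip
\textbf{Step 2.} \emph{If $z$ and $A$ lie in the same copy of $E_0$ and $z$ is algebraic over $A$ in $\mc K$, then $z\in\mathrm{cl}(A)$.} Otherwise there is a basis $A'+z$ with $A\subset\mathrm{cl}(A')$. The relation that we fixed has a non-zero leading coefficient on $\tilde Y_j$. So (H2) for function fields gives $d(A'+z)\le C\sum_{a\in A}d(A'+a)=o(D)$, a contradiction. In particular, $l_\alpha$ and $\tr_\alpha$ have the same closure.

\smallskip
\textbf{Step 3.} \emph{With probability at least $31/32$ there is $I\subset Q$ such that $l_I=\{l_\alpha:\alpha\in I\}$ is independent and $l_\alpha,m_\alpha\in\mathrm{cl}(l_I)$ for all $\alpha\in Q-I$.}

Start with $I=\emptyset$, and go through the copies of $\Sigma$ in turn, revealing their curves in order. Suppose that $\beta_i$ is about to be drawn from $\mc F$. If $\mathrm{cl}(l_I)$ contains the traces of $2\xi$ members of $\mc F$, then by Lemma \ref{position} and Step 2 it contains every member of this copy of $E_0$ that lies in $\mc K'$. These include $l_{\beta_{i'}}$ and $m_{\beta_{i'}}$ for all $i'\ge i$, however $Q$ is completed. In this case we stop working on this copy. Otherwise we add $\beta_i$ to $I$, and $l_I$ stays independent except with probability $2\xi/|\mc F|$. There are at most $2\xi$ draws, so the total probability of failure is at most $1/32$.

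\smallskip
\textbf{Step 4.} \emph{For such an $I$, the set $l_I$ is a basis.} By Step 2 the functions $l_\alpha,m_\alpha$ with $\alpha\in Q$ span the matroid. So $l_I$ extends to a basis $B$ by adding some $m_\alpha$ with $\alpha\in I$. Suppose that $m_\beta$ is one of the added elements, and put $A=B-l_\beta-m_\beta$. Since $Y_j$ is isotropic, \eqref{wolpert} gives $\sum_{\alpha\in Q}\pm d\log l_\alpha\wedge d\log m_\alpha=0$ on $\tilde Y_j$. Take the wedge product with $\Omega_A$. The terms with $\alpha\in I-\beta$ disappear, and we are left with
\[
\Omega_B=\sum_{\alpha\in Q-I}\pm\,\Omega_{A+l_\alpha+m_\alpha}.
\]
Each tuple on the right lies in $\mathrm{cl}(B-m_\beta)$, so it has degree $o(D)$. Lemma \ref{forms} now gives $d(B)=o(D)$, which is absurd. Hence $B=l_I$, and the traces of the curves of $I$ form a basis. This proves the claim and the proposition.\qed

\part{Heights along the random walk}\label{p:two}

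\section{Expansion}\label{s:expansion}

\subsection{One twist}
For $u,v$ in the support of $\nu^p$, define
\[
w(u,v)=v^{-1}\tau_P^{2K}u\in G_0^p,
\]
where the twist acts on every factor. The integer $K$ is fixed by the next lemma. What matters is that it does not depend on $\phi$.

\begin{lem}\label{onetwist}
If $K$ is large enough, then for every $\phi\in G^p$ there are a set $\mc G(\phi)$ of $\nu^p$-measure at least $15/16$ and a non-empty open set $U_\phi\subset U$ with the following property. If $Y$ is isotropic and meets $U_\phi^p$, if $u$ controls $Y$, and if $v\in\mc G(\phi)$, then
\[
2h(y)\preceq_Yh(\phi\,w(u,v)\,y).
\]
The implied constant may depend on $\phi$.
\end{lem}

\begin{proof}
Apply Proposition \ref{control} to the graph of each entry $\phi_i$ of $\phi$. Let $\mc G(\phi)$ consist of those $v$ such that, for each $i$, some pair $(v_i,v_i')$ in the support of $\nu^2$ controls the graph of $\phi_i$. This set has measure at least $15/16$. We have $h_P(v_i'x)\le Ch(x)+C$ by \eqref{trivial}. So for $v\in\mc G(\phi)$, and for all $z$ with entries in a non-empty open set,
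\[
h(vz)\le C\big(h_P(vz)+h(\phi z)\big)+O_\phi(1),
\]
where $C$ does not depend on $\phi$.

Take $z=w(u,v)y$, so that $vz=\tau_P^{2K}uy$. Twisting along $P$ does not change the traces of $P$, so $a:=h_P(uy)$ equals $h_P(vz)$. For a suitable $U_\phi$, control, the inequality above and Lemma \ref{twist} give respectively
\[
h(uy)\preceq_YCa,\qquad h(vz)\preceq_YC(a+h(\phi z)),\qquad Ka\preceq_YC(h(uy)+h(vz)).
\]
We also have $h(y)\preceq_YCh(uy)$. None of the displayed multiplicative constants depends on $K$ or $\phi$. For large $K$ we deduce $h(y)\preceq_Y(C/K)\,h(\phi z)$, and the lemma follows.
\end{proof}

\subsection{Positive drift}

\begin{pro}\label{drift}
There is an even integer $T$ with the following property. For every non-elementary isotropic $Y\subset X^p$ there is a function $\kappa$ of $\gamma_T$ such that
\[
|\log\kappa|\le C,\qquad\EE\log\kappa\ge1,\qquad\kappa\,h(y)\preceq_Yh(\gamma_Ty).
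\]
\end{pro}

\begin{proof}
We may let $\kappa$ depend on additional random choices, since we can afterwards keep the largest value that occurs for each value of $\gamma_T$.

Choose an even $\ell$ such that every $w(u,v)$ lies in the support of $\gamma_\ell$. For a small $\eta>0$, the product of a \emph{block} of $\ell$ steps can be sampled as follows. With probability $\eta$ the block is \emph{special} and equals $w(u,v)$, where $u,v$ are independent with law $\nu^p$. Otherwise it is drawn from a complementary law.

Let $q$ be a large integer and $T_1=\ell q^3$. Consider $q^3$ consecutive blocks, divided into $q^2$ \emph{groups} of $q$ blocks. Let $U_1$ be the intersection of the sets $\psi U_\phi$, over all $\psi\in G$ and $\phi\in G^p$ with word lengths at most $T_1$.

\smallskip
\textbf{Step 1.} \emph{The case where $Y$ meets $U_1^p$.} For $1\le i\le q^3+1$, let $Y_i$ be the image of $Y$ under the blocks before the $i$-th. Let $\phi_{ij}$ be the product of the blocks strictly between $i$ and $j$. Say that a special block $i$, equal to $w(u_i,v_i)$, is \emph{linked} to $j>i$ if $u_i$ controls $Y_i$ and $v_i\in\mc G(\phi_{ij})$. By Lemma \ref{onetwist}, heights are then generically doubled in passing from $Y_i$ to $Y_j$.

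Fix a group and an index $j$ after it. Except with probability $e^{-cq}$, the group has $s\ge\eta q/2$ special blocks. Condition on the positions of the special blocks and on the values of the others. The variety $Y_i$ depends only on earlier blocks. Revealing the blocks in increasing order, we see that $u_i$ fails to control $Y_i$ for at least $s/2$ special blocks of the group with probability at most $2^s32^{-s/2}$. The element $\phi_{ij}$ depends only on later blocks. Revealing the blocks in decreasing order, we see that $v_i\notin\mc G(\phi_{ij})$ for at least $s/2$ of them with probability at most $2^s16^{-s/2}$. If neither event occurs, some block of the group is linked to $j$.

So, outside an event of probability $Cq^5e^{-cq}$, for every group and every later index $j$ the group contains a block linked to $j$. In that case choose a block of the last group linked to $q^3+1$, then a block of the previous group linked to that block, and so on. This gives $q^2$ consecutive doublings. On the fewer than $q$ initial blocks we use \eqref{trivial}. We can thus take $\kappa=2^{q^2}e^{-Cq}$ for the time $T_1$. On the exceptional event \eqref{trivial} allows $\kappa=e^{-Cq^3}$. The constants here do not depend on $q$, so we can fix $q$ with $\EE\log\kappa\ge2$.

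\smallskip
\textbf{Step 2.} \emph{The general case.} Consider $m$ consecutive periods of length $T_1$. In each period use Step 1 if the current image of $Y$ meets $U_1^p$, and use \eqref{trivial} otherwise. Let $\kappa$ be the product of the $m$ factors. If $y_0\in Y$ is non-elementary, then
\[
\EE\log\kappa\ge2m-(2+CT_1)\sum_{j<m}\PP[\gamma_{jT_1}y_0\notin U_1^p].
\]
By Lemma \ref{escape} this is at least $1$ for some $m$ independent of $Y$. Take $T=mT_1$.
\end{proof}

\subsection{Large deviations}
For a curve $Y\subset X$, let $\deg Y$ be the largest degree $d(z)$ of a coordinate $z$ on $Y$.

\begin{pro}\label{ld}
Let $Y\subset X^p$ be non-elementary and isotropic, and let $n\ge1$. Put $S=(e^n\|Y\|)^C$. With probability at least $1-Ce^{-cn}$ the following hold.
\begin{enumerate}[(a)]
\item We have $e^{cn}h(y)\le h(\gamma_ny)+S$ outside a union of at most $S$ proper closed subsets of $Y$, each of size at most $S$.
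\item If $p=1$ and $Y$ is a curve, then $\deg\gamma_nY\ge e^{cn}\deg Y/2N$.
\end{enumerate}
The constants do not depend on $Y$.
\end{pro}

\begin{proof}
Apply Proposition \ref{drift} successively to $Y,\gamma_TY,\gamma_{2T}Y,\dots$, and use \eqref{trivial} for the fewer than $T$ remaining steps. The logarithms of the factors $\kappa$ are bounded and have conditional mean at least $1$. By Azuma's inequality, the product of all factors is at least $e^{cn}$ with probability at least $1-Ce^{-cn}$. All the varieties involved have size at most $e^{Cn}\|Y\|$. When we compose the inequalities, each additive error is multiplied by at most $e^{Cn}$. When we pull an exceptional set back to $Y$, its size is multiplied by at most $e^{Cn}$. This proves (a).

On a curve, Lemma \ref{cramer}(b) gives
\[
h(\gamma_ny)\le2N\,\frac{\deg\gamma_nY}{\deg Y}\,h(y)+O(1)
\]
for all but finitely many $y$. As $h$ is unbounded on $Y$, (b) follows from (a).
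\end{proof}

For a single point, the additive error makes (a) useless. To get started from a point of small height we use Zhang's theorem \cite{Zh}, \cite[Theorem 4.2.2]{BG}: a closed subset of $\mathbb{G}_m^r$ contains finitely many maximal torsion cosets, and on their complement the sum of the heights of the coordinates has a positive lower bound.

\begin{pro}\label{point}
For every non-elementary $x\in X$ and every $n\ge1$ we have $\PP[h(\gamma_nx)\le e^{cn}]\le Ce^{-cn}$. The constants do not depend on $x$.
\end{pro}

\begin{proof}
Apply Proposition \ref{drift} to the Galois orbit of $x$. In dimension $0$ the additive error is bounded. So there is $H\ge1$ such that $h(\gamma_Tx)\ge\kappa h(x)/2$ whenever $h(x)\ge H$. Put $V(x)=\log\max(h(x),H)$. Then $V(\gamma_{jT}x)$ is a submartingale with bounded increments, and its drift is at least $1-\log2$ at points of height at least $H$.

\medskip
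\noindent\textbf{Claim.} \emph{There is a finite subset of $G_0$ that contains, for each non-elementary $x$, an element $\phi$ with $h(\phi x)\ge2H$.}
\medskip

Let $a,b\in\pi_1(\Sigma)$ generate the group of a one-holed torus. The eigenvalues of the four simple curves $a,b,ab,ab^{-1}$ lie on the hypersurface
\[
(z_1+z_1^{-1})(z_2+z_2^{-1})-z_3-z_3^{-1}-z_4-z_4^{-1}=0.
\]
The exponents of this Laurent polynomial are $\pm v_1,\dots,\pm v_4$ for a basis $(v_i)$ of $\R^4$. If it vanished on a coset $\{z^v=\zeta\}$, every exponent would differ from another one by a multiple of $v$. Then $v$ would involve all four $v_i$, whereas a difference of two exponents involves at most two. So the torsion cosets in the hypersurface have dimension at most $2$. The traces of $a,b,ab$ are algebraically independent on $X$. By Zhang's theorem there is $\delta>0$ such that, on a non-empty open subset of $X$, one of the four eigenvalues has height at least $\delta$.

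Extend each of the four curves to a pants decomposition, and apply Lemma \ref{twist} with an exponent $K'$ that is large in terms of $H/\delta$. We find a non-empty open set $U_2$ such that, for $x'\in U_2$, either $x'$ or one of the four points $\tau_Q^{2K'}x'$ has height at least $2H$. By Lemma \ref{escape}, every non-elementary $x$ is moved into $U_2$ by an element of $G_0$ of bounded length. This proves the claim.

Let $T'$ be a multiple of $T$ such that the support of $\gamma_{T'}$ contains this finite set. Then $\EE V(\gamma_{T'}x)\ge V(x)+c$ for every non-elementary $x$. If $h(x)\ge H$ this follows from the first paragraph. If $h(x)<H$ it follows from the claim, because $V(x)$ is then the minimum of $V$. Azuma's inequality completes the proof.
\end{proof}

\section{The bounded height theorem}\label{s:height}

\subsection{Removing the exceptional sets}
The points of $X_n$ depend on the whole walk, so they could lie in the exceptional sets of Proposition \ref{ld}. However, the components of these sets are again isotropic, and they are independent of the later steps. This allows an induction on the dimension.

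\begin{pro}\label{descent}
There is $C_1$ with the following property. Let $R\ge1$ be an integer, and let $Y\subset X^p$ be isotropic with $\|Y\|\le e^R$. With probability at least $1-C_1e^{-R}$, every non-elementary $y\in Y$ satisfies
\begin{equation}\label{mp}
h(y)\le\frac12\max_{t\le C_1R}h(\gamma_ty)+e^{C_1R}.
\end{equation}
\end{pro}

\begin{proof}
We construct deterministic times $t_j\le A_jR$ and random families $\mc Y_j$ of non-elementary subvarieties of $Y$, where the $A_j$ are constants. Outside an event of probability $A_je^{-R}$, they have the following properties.
\begin{itemize}
\item The family $\mc Y_j$ depends only on the first $t_j$ steps.
\item It has at most $e^{A_jR}$ members, each of size at most $e^{A_jR}$ and of dimension at most $2\xi-j$.
\item Its members cover the non-elementary $y\in Y$ for which $2h(y)>h(\gamma_ty)+e^{A_jR}$ for all $t\le t_j$.
\end{itemize}
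We may assume that $Y$ is non-elementary, and start with $t_0=0$ and $\mc Y_0=\{Y\}$.

Given $\mc Y_j$, put $t_{j+1}=t_j+\Lambda R$ for a large integer $\Lambda$ depending on $A_j$. For each $Y'\in\mc Y_j$, apply Proposition \ref{ld} to $\gamma_{t_j}Y'$ and to the steps between $t_j$ and $t_{j+1}$. The probability that one of these applications fails is at most $Ce^{A_jR-c\Lambda R}\le Ce^{-R}$. The gain $e^{c\Lambda R}$ is more than twice the loss $e^{Ct_j}$ allowed by \eqref{trivial} over the first $t_j$ steps. Hence $2h(y)\le h(\gamma_{t_{j+1}}y)+e^{A_{j+1}R}$ on $Y'$, outside the pull-backs of the exceptional sets. Let $\mc Y_{j+1}$ consist of the non-elementary components of these pull-backs. The bounds on their number and size follow from (S).

Since $\mc Y_{2\xi+1}$ is empty, the proposition follows.
\end{proof}

\subsection{The proof of Theorem \ref{main:height}}
We may assume that $R$ is large. Recall that $x_t=s_t^{-1}x_{t-1}$. Seen from a fixed time $t$, the points $x_{t+j}$ and $x_{t-j}$ are the images of $x_t$ under two independent walks on $G$, with laws $\check\mu$ and $\mu$.

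Consider first $X_n=L\cap f_nL$, so that $x_0,x_n\in L$. For each $t$ we apply Proposition \ref{descent} in one of three ways.
\begin{itemize}
\item If $C_1R\le t\le n-C_1R$, we use the diagonal of $X^2$, which contains $(x_t,x_t)$, and the pair of walks.
\item If $t<C_1R$, then $x_t$ lies in $f_t^{-1}L$. This variety is independent of the steps after $t$ and has size at most $e^{C_2R}$, for an integer constant $C_2$. We use it with the forward walk, and with $C_2R$ in place of $R$.
\item If $t>n-C_1R$, we use $s_{t+1}\cdots s_nL$ and the backward walk in the same way.
\end{itemize}
Since $R\le cn$, only times in $[0,n]$ are involved. So with probability at least $1-Cne^{-R}$, every non-elementary $x\in X_n$ satisfies
\[
h(x_t)\le\frac12\max_{0\le t'\le n}h(x_{t'})+e^{CR}\qquad\text{for all }0\le t\le n.
\]
Taking the maximum over $t$ gives $\max_th(x_t)\le2e^{CR}$.

If $X_n$ is the fixed point set of $f_n$, extend $s_t$ and $x_t$ periodically with period $n$. Any $n$ consecutive steps are independent, so we can use the diagonal for every $t$. The conclusion is the same.\qed

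\part{Arithmetic of random 3-manifolds}\label{p:three}

\section{Points of small degree}\label{s:small}

\subsection{Interpolation}
Put $J=16\xi+5$. The following lemma of Bombieri--Pila type is proved in Appendix \ref{a:interp}. Notice that the degree of the polynomials it provides does not depend on $S$.

\begin{lem}\label{interp}
Let $Y\subset X$ have size at most $S$, and let $z_1,\dots,z_J$ be polynomials over $\Q$ of degree at most $S$ in the coordinates. For every integer $\Delta\ge C$ there is a set of at most $(S\Delta)^C$ non-zero polynomials $F$ in $J$ variables, with coefficients in $\{0,\pm1\}$ and of degree less than $\Delta$ in each variable, with the following property. If $y\in Y$ has $[\Q(y):\Q]\le\Delta$ and $h(z_i(y))\le\Delta$ for all $i$, then $F(z_1(y),\dots,z_J(y))=0$ for some $F$ in the set.
\end{lem}

To see that these equations are non-trivial on $Y$, we restrict them to a curve.

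\begin{lem}\label{zero}
Let $z_1,\dots,z_J$ be non-constant functions on a curve, with $d(z_{i+1})\ge2\Delta\,d(z_i)$ for all $i<J$. Then they satisfy no non-zero polynomial over $\Q$ of degree less than $\Delta$ in each variable.
\end{lem}

\begin{proof}
Take such a relation among $z_1,\dots,z_i$ with $i$ minimal. By minimality, its leading coefficient as a polynomial in $z_i$ does not vanish on the curve. So (H2) for function fields gives $d(z_i)\le\Delta\sum_{j<i}d(z_j)<d(z_i)$, a contradiction.
\end{proof}

\subsection{No trajectory has small degree and small height}

\begin{pro}\label{nolow}
There is $C_3$ such that, for every integer $R\ge1$, the following holds with probability at least $1-C_3e^{-R}$. There is no non-elementary $x\in X$ with
\[
[\Q(x):\Q]\le e^R\qquad\text{and}\qquad h(\gamma_tx)\le e^R\text{ for all }t\le C_3R.
\]
\end{pro}

\begin{proof}
We may assume that $R$ is large. Put $\Delta=\lceil e^R\rceil$. Say that a non-elementary point $x$ is \emph{low until $t'$} if it has degree at most $e^R$ and $h(\gamma_tx)\le e^R$ for all $t\le t'$.

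As in Proposition \ref{descent}, we construct times $t_j\le A_jR$ and families $\mc Y_j$ of non-elementary subvarieties of $X$, outside an event of probability $A_je^{-R}$. The family $\mc Y_j$ depends only on the first $t_j$ steps. It has at most $e^{A_jR}$ members, each of size at most $e^{A_jR}$ and of dimension at most $2\xi-j$. Its members cover the points that are low until $t_j$. We start with $t_0=0$ and $\mc Y_0=\{X\}$.

Suppose that $\mc Y_j$ is given, with $j<2\xi$. Members of dimension $0$ are passed on to $\mc Y_{j+1}$. In each member $Y$ of positive dimension, choose a curve $Z$ through a non-elementary point. Curves are isotropic. Let $\Lambda$ be a large integer depending on $A_j$, and consider the times $t_j+i\Lambda R$ for $1\le i\le J$. Let $t_{j+1}$ be the last of them. By Proposition \ref{ld}(b) and a union bound, outside an event of probability $Ce^{-R}$, the number $\deg\gamma_tZ$ is multiplied by at least $2\Delta$ from each of these times to the next, for all the chosen curves.

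Let $z_i(y)$ be a coordinate of $\gamma_{t_j+i\Lambda R}\,y$ of largest degree on $Z$. Apply Lemma \ref{interp} to $Y$ and $z_1,\dots,z_J$. The points of $Y$ that are low until $t_{j+1}$ lie on at most $e^{CR}$ sets
\[
Y\cap\{F(z_1,\dots,z_J)=0\},
\]
each of size at most $e^{CR}$. By Lemma \ref{zero} none of them contains $Z$, so they are proper subsets of $Y$. Put their non-elementary components into $\mc Y_{j+1}$. By (S) this completes the inductive step.

The family $\mc Y_{2\xi}$ consists of at most $e^{A_{2\xi}R}$ Galois orbits of non-elementary points. Choose a non-elementary $x$ in each, and apply Proposition \ref{point} to $\gamma_{t_{2\xi}}x$ and the next $\Lambda R$ steps, with $\Lambda$ large. Outside an event of probability $Ce^{-R}$, all these points reach a height greater than $e^R$. So do their conjugates, because the action is defined over $\Q$. Hence no point is low until $t_{2\xi}+\Lambda R$.
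\end{proof}

\section{The proofs of the main results}\label{s:proofs}

\subsection{The proof of Theorem \ref{main:reps}}
Apply Proposition \ref{nolow} to the walk $\gamma_t=f_t^{-1}$ with $R=\lfloor n/C_3\rfloor$. Apply Theorem \ref{main:height} with the parameter $\lfloor c'n\rfloor$, where $c'$ is so small that the resulting height bound is at most $e^R$. With probability at least $1-Ce^{-cn}$ both conclusions hold. Then every non-elementary algebraic $x\in X_n$ satisfies
\begin{equation}\label{final}
h(x)\le e^R\qquad\text{and}\qquad[\Q(x):\Q]>e^R.
\end{equation}

We claim that every non-elementary complex point of $X_n$ is isolated. Being non-elementary is an open condition in the classical topology. So otherwise $X_n$ would contain a curve defined over $\overline\Q$ with a non-empty classically open subset of non-elementary points. A non-constant coordinate maps this subset onto a set with non-empty interior in $\CC$, which contains algebraic numbers of arbitrarily large height. This contradicts \eqref{final}.

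Hence the non-elementary points of $X_n$ are algebraic and finite in number. Since $\|X_n\|\le e^{Cn}$, property (S) shows that their degrees are at most $e^{Cn}$. A non-elementary representation is irreducible, so it is determined up to conjugacy by its character. This proves the theorem for $M_f$.

A non-elementary representation of $\pi_1(T_f)$ restricts to a non-elementary representation of $\pi_1(\Sigma)$, because this subgroup contains the commutator subgroup. The character $x$ of the restriction is fixed by $f$. By Schur's lemma the restriction has at most two extensions to $\pi_1(T_f)$. So there are finitely many conjugacy classes, and the trace field of each has degree at most $2$ over $\Q(x)$.\qed

\subsection{The proof of Theorem \ref{main:field}}
Outside an event of exponentially small probability, $M_f$ is hyperbolic \cite{LMW}, and $f$ is pseudo-Anosov \cite{Ma12}, so that $T_f$ is hyperbolic too. Let $M$ be either manifold. Its holonomy lifts to $\SL$ \cite{Cu} and is non-elementary. The trace field of the lift contains $k(M)$, so Theorem \ref{main:reps} gives the upper bound. Let $x\in X_n$ be the corresponding character of $\pi_1(\Sigma)$. The field $\Q(x)$ is generated by $N$ numbers whose squares lie in $k(M)$. So $[k(M):\Q]\ge2^{-N}[\Q(x):\Q]$, and \eqref{final} gives the lower bound.\qed

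\subsection{The proof of Corollary \ref{main:comm}}
Let $M'$ be a manifold as in the statement. If it is commensurable with $M_f$, then its trace field has degree at least $e^{cn}$ by Theorem \ref{main:field}. If there is a map $M_f\to M'$ of non-zero degree, then the image of $\pi_1(M_f)$ has finite index in $\pi_1(M')$, and Theorem \ref{main:reps} gives the same bound.

A triangulation of $M'$ with $t$ tetrahedra yields a presentation of $\pi_1(M')$ with at most $6t$ generators and with relators of length at most $3$. So $\mathrm{Hom}(\pi_1(M'),\SL)$ is cut out by equations of degree at most $3$ in at most $24t$ variables, and has at most $3^{24t}$ irreducible components over $\CC$. By local rigidity the conjugacy class of the lifted holonomy is one of these components, and so are its Galois conjugates. Hence $3^{24t}\ge e^{cn}$.\qed

\appendix

\section{Zariski dense orbits}\label{a:dense}

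We prove Lemma \ref{dense} by the method of Goldman and Xia \cite{GX}. We use the following theorem of Gallo, Kapovich and Marden \cite[Part A]{GKM}: if $\rho$ is a non-elementary representation of $\pi_1(\Sigma)$, then there is a pants decomposition $Q$ such that $\rho$ maps the group of each pair of pants isomorphically onto a Schottky group.

Let $x$ be the character of $\rho$. We work over $\CC$. Let $V$ be an irreducible component of the Zariski closure of $Gx$ that contains $x$. It is preserved by a subgroup of finite index in $G$.

\medskip
\noindent\textbf{Claim.} \emph{For every essential simple closed curve $\alpha$, the function $\tr_\alpha$ takes a value outside $[-2,2]$ on $V$.}
\medskip

If $\alpha\in Q$, this happens at $x$. Otherwise $\alpha$ crosses $Q$, and $\tau_Q^j\alpha$ is represented by $b_1^j\cdots b_s^j\alpha$. Here $b_1,b_2,\dots$ generate the stabilizers of the successive lifts of $Q$ crossed by the axis of $\alpha$, and $b_{s+1}=\alpha b_1\alpha^{-1}$. The elements $b_i$ and $b_{i+1}$ lie in the group of one pair of pants and do not commute. So their images are loxodromic and have no common fixed point. Write $\rho(b_i)^j=\lambda_i^j(\Pi_i+o(1))$, where $|\lambda_i|>1$ and $\Pi_i$ is the projection onto the attracting line along the repelling line. The condition on fixed points gives $\tr(\Pi_1\cdots\Pi_s\rho(\alpha))\ne0$. Hence $\tr_\alpha(\tau_Q^{-j}x)\to\infty$. As $\tau_Q^{-j}x\in V$ for infinitely many $j>0$, the claim follows.

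By the claim, we can choose a smooth point $y$ of $V$ that is an irreducible character and at which no simple closed curve has a root of unity as an eigenvalue. Indeed, we only have to avoid countably many proper subvarieties of $V$. Fix a simple closed curve $\alpha$. Twisting $y$ along $\alpha$ by the centralizer of the image of $\alpha$ defines a morphism $\CC^*\to X$. A power of the Dehn twist preserves $V$, so infinitely many points of $\CC^*$ are mapped into $V$. Hence all of $\CC^*$ is. By \cite{Go86}, the Hamiltonian vector of $\tr_\alpha$ at $y$ is therefore tangent to $V$. These vectors span $T_yX$, because the $\tr_\alpha$ generate the coordinate ring and $\omega$ is non-degenerate. So $V=X$.\qed

\section{The interpolation lemma}\label{a:interp}

We prove Lemma \ref{interp}. The argument is of a standard kind; compare \cite{BNZ}. It uses the following form of the Yomdin--Gromov lemma.

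\begin{thm}[Binyamini--Novikov {\cite[Theorem 1]{BN}}]\label{yg}
Let $A\subset[0,1]^m$ be a semialgebraic set of dimension $r$, defined by polynomial equations and inequalities whose degrees add up to $\beta$. For every $s\ge1$, the set $A$ is covered by the images of $\mathrm{poly}_m(\beta)\,s^r$ maps $\psi:(0,1)^r\to A$ of class $C^s$ with $|\partial^a\psi|/a!\le1$ for all $|a|\le s$.
\end{thm}

\begin{proof}[Proof of Lemma \ref{interp}]
Divide $Y(\CC)$ into $2^J$ parts according to which of the $|z_i|$ exceed $1$. On each part replace those $z_i$ by their inverses. This does not change heights, and it is undone by passing to a reciprocal polynomial. So it suffices to treat one part, whose image $A$ under $(z_1,\dots,z_J)$ lies in the closed unit polydisc.

The set $A$ is semialgebraic of dimension at most $r=4\xi$. By quantifier elimination in a bounded number of variables \cite{BPR}, it is a union of at most $S^C$ sets as in Theorem \ref{yg} with $\beta\le S^C$. Put $s=\Delta^4$. After rescaling, we cover $A$ by $(S\Delta)^C$ maps $\psi:(0,1)^r\to\CC^J$ whose complex coordinates satisfy $|\partial^a\psi_i|/a!\le4$ for $|a|\le s$. Subdivide $(0,1)^r$ into cubes of side $1/(2r)$. We find one polynomial for each $\psi$ and each such cube.

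Let $F$ have coefficients in $\{0,\pm1\}$ and degree less than $\Delta$ in each variable. Up to order $s$, the Taylor series of $\psi_i$ at any point is majorized by $4\prod_j(1-u_j)^{-1}$. Taking products of at most $J\Delta$ such series and evaluating at $u_j=1/2$, we get
\begin{equation}\label{taylor}
|\partial^a(F\circ\psi)|/a!\le e^{C\Delta}2^{|a|}\qquad(|a|\le s).
\end{equation}
There are at most $s^r$ Taylor coefficients of order less than $s$ at the centre of the cube. By \eqref{taylor}, the possible vectors of these coefficients are covered by $\exp(Cs^{r+1})=\exp(C\Delta^{J-1})$ boxes of diameter $2^{-s}$. On the other hand, there are $2^{\Delta^J}$ polynomials with coefficients in $\{0,1\}$. For large $\Delta$, two of them fall into the same box. Let $F$ be their difference.

Every point of the cube is within $\ell^1$-distance $1/4$ of the centre. So Taylor's formula and \eqref{taylor} give
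\[
|F\circ\psi|\le(s^r+e^{C\Delta})\,2^{-s}\le e^{-\Delta^4/2}
\]
on the cube. Now let $y$ be as in the lemma, with $(z_i(y))$ in the image of the cube. The number $F(z_1(y),\dots,z_J(y))$ has degree at most $\Delta$, and by (H1) it has height at most $C\Delta^2$. By (H3) it is either zero or at least $e^{-C\Delta^3}$ in absolute value. For large $\Delta$ it must be zero.
\end{proof}

\begin{thebibliography}{Ma12}

\bibitem[BPR]{BPR} S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.

\bibitem[BN]{BN} G. Binyamini and D. Novikov, \emph{Complex cellular structures}, Ann. of Math. 190 (2019).

\bibitem[BNZ]{BNZ} G. Binyamini, D. Novikov and B. Zak, \emph{Wilkie's conjecture for Pfaffian structures}, Ann. of Math. 199 (2024).

\bibitem[BG]{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge Univ. Press, 2006.

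\bibitem[BP]{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).

\bibitem[BJS]{BJS} G. Boxall, G. Jones and H. Schmidt, \emph{Rational values of transcendental functions and arithmetic dynamics}, arXiv:1808.07676.

\bibitem[BH]{BH} P. Br\"and\'en and J. Huh, \emph{Lorentzian polynomials}, Ann. of Math. 192 (2020).

\bibitem[BrG]{BrG} E. Breuillard and I. Glazer, \emph{Word maps and random words}, arXiv:2502.00417.

\bibitem[Bu]{Bu} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[Cu]{Cu} M. Culler, \emph{Lifting representations to covering groups}, Adv. Math. 59 (1986).

\bibitem[DT]{DT} N. Dunfield and W. Thurston, \emph{Finite covers of random 3-manifolds}, Invent. Math. 166 (2006).

\bibitem[FSV]{FSV} P. Feller, A. Sisto and G. Viaggi, \emph{Uniform models and short curves for random 3-manifolds}, arXiv:1910.09486.

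\bibitem[GKM]{GKM} D. Gallo, M. Kapovich and A. Marden, \emph{The monodromy groups of Schwarzian equations on closed Riemann surfaces}, Ann. of Math. 151 (2000).

\bibitem[GJ]{GJ} S. Garoufalidis and B. Jeon, \emph{On the trace fields of hyperbolic Dehn fillings}, arXiv:2103.00767.

\bibitem[Go84]{Go84} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).

\bibitem[Go86]{Go86} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

\bibitem[GX]{GX} W. Goldman and E. Xia, \emph{Ergodicity of mapping class group actions on $\mathrm{SU}(2)$-character varieties}, in Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.

\bibitem[Gou]{Gou} S. Gou\"ezel, \emph{Exponential bounds for random walks on hyperbolic spaces without moment conditions}, Tunisian J. Math. 4 (2022).

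\bibitem[Ha09]{Ha09} P. Habegger, \emph{On the bounded height conjecture}, Int. Math. Res. Not. (2009).

\bibitem[Ha17]{Ha17} P. Habegger, \emph{Quasi-equivalence of heights and Runge's theorem}, in Number theory: Diophantine problems, uniform distribution and applications, Springer, 2017.

\bibitem[Hat]{Hat} A. Hatcher, \emph{On the boundary curves of incompressible surfaces}, Pacific J. Math. 99 (1982).

\bibitem[Je]{Je} B. Jeon, \emph{Hyperbolic three manifolds of bounded volume and trace field degree II}, arXiv:1409.2069.

\bibitem[Ke]{Ke} S. Kerckhoff, \emph{Earthquakes are analytic}, Comment. Math. Helv. 60 (1985).

\bibitem[KPS]{KPS} T. Krick, L. M. Pardo and M. Sombra, \emph{Sharp estimates for the arithmetic Nullstellensatz}, Duke Math. J. 109 (2001).

\bibitem[LMW]{LMW} A. Lubotzky, J. Maher and C. Wu, \emph{Random methods in 3-manifold theory}, Proc. Steklov Inst. Math. 292 (2016).

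\bibitem[MR]{MR} C. Maclachlan and A. Reid, \emph{The arithmetic of hyperbolic 3-manifolds}, Springer, 2003.

\bibitem[Ma10]{Ma10} J. Maher, \emph{Random Heegaard splittings}, J. Topol. 3 (2010).

\bibitem[Ma12]{Ma12} J. Maher, \emph{Exponential decay in the mapping class group}, J. Lond. Math. Soc. 86 (2012).

\bibitem[MS]{MS} Y. Matsuzawa and K. Sano, \emph{On the height boundedness of periodic and preperiodic points of dominant rational self-maps on projective varieties}, arXiv:2603.09010.

\bibitem[Sc]{Sc} H. Schmidt, \emph{Counting rational points and lower bounds for Galois orbits}, arXiv:1802.02192.

\bibitem[Th]{Th} W. Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039.

\bibitem[Vi]{Vi} G. Viaggi, \emph{Volumes of random 3-manifolds}, J. Topol. 14 (2021).

\bibitem[Wo]{Wo} S. Wolpert, \emph{On the Weil--Petersson geometry of the moduli space of curves}, Amer. J. Math. 107 (1985).

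\bibitem[YD]{YD} J. W. Yap and T.-C. Dinh, \emph{Lower bounds for Galois orbits of periodic points for polarized endomorphisms}, arXiv:2512.02343.

\bibitem[Ze]{Ze} M. Zevenbergen, \emph{Arithmetic hyperbolic manifolds with bounded rank}, arXiv:2610.18841.

\bibitem[Zh]{Zh} S. Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995).

\end{thebibliography}

\end{document}
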